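\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\title{The exponential resolvent bound on Lipschitz obstacles:\\ a proof in the plane and a counterexample in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Outside a smooth obstacle, the cut-off resolvent of the Helmholtz equation is bounded by $e^{Ck}$, and transient waves with regular data decay at least logarithmically. We decide whether this resolvent bound extends to sound-soft Lipschitz obstacles. In two dimensions it always does. In three dimensions it does not, and the logarithmic decay estimate and the Lebeau--Robbiano spectral inequality fail with it. We also prove a bound $\exp(Ck^M)$ for all Lipschitz obstacles, sound-soft or penetrable.\\
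{\bf AMS Subject classification.} 35P25, 35J05, 35L05, 35B60, 65N38
\end{abstract}

\section{Introduction}

This paper asks how long a non-smooth obstacle can hold an acoustic wave. For smooth obstacles the answer is a theorem of Burq \cite{Bu}: whatever the shape, the cut-off resolvent at wavenumber $k$ is bounded by $e^{Ck}$, and the local energy norm of a wave with one extra derivative is $O(1/\log t)$. We prove that the resolvent bound holds for every sound-soft Lipschitz obstacle in the plane. We then construct a Lipschitz obstacle in $\mathbb R^3$ for which both statements are false.

The question comes from the theory of boundary integral equations, where Lipschitz boundaries are the standard setting. Qiu and Sayas \cite{QS} analyse the time domain Costabel--Stephan system on an arbitrary Lipschitz obstacle, and they follow the dependence of their bounds on time. They also point out that much of the analysis of frequency-robust formulations stops at smooth scatterers. Energy estimates like theirs do not detect decay. Decay in time, and the size of the inverses of the integral operators at real frequencies, both depend on the resolvent on the real axis.

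For smooth boundaries, Burq's bound was extended to penetrable obstacles by Bellassoued \cite{Be}, and exponential growth does occur \cite{BCGLL}. For Lipschitz boundaries there are sharp bounds under star-shapedness assumptions \cite{CM,MS}, and polynomial bounds outside a set of frequencies of small measure \cite{LSW}. A polynomial bound at all frequencies implies fast decay in time \cite{AB}. When only the zeroth order coefficient jumps, estimates for bounded potentials give $\exp(Ck^{4/3}\log k)$; see \cite{KV,Sh}, and \cite{LSV} for recent work. The closest positive result is the spectral inequality of Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ}, which requires the Lipschitz domain to be locally star-shaped. We know of no earlier bound valid at all frequencies for a general Lipschitz obstacle. Our example also shows that the additional hypothesis in \cite{AEWZ} cannot simply be dropped.

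Two questions are left open. We prove the bound $\exp(Ck^M)$ for every Lipschitz obstacle, but in three dimensions we only show that $M=1$ is impossible in general. For the transmission problem of \cite{QS} we prove the same bound, and we do not decide whether $M=1$ is possible.

The planar theorem combines a Carleman estimate of the type in \cite{FI} with a propagation of maxima in the spirit of Bony \cite{Bo}. The counterexample consists of thin circular grooves, each with one obliquely corrugated wall. Fast decay is obtained by switching repeatedly between modes. This idea goes back to Pli\'s \cite{Pl} and Meshkov \cite{Me}, who were free to choose the coefficients of the equation. Here the coefficients are constant and only the boundary can be chosen. The standard tools are Gaussian beams \cite{Ho,Ra}, analytic symbols \cite{Sj} and solvability in weighted spaces \cite{Ho}. The new ingredients are the geometry of the groove, and a lemma that removes a small boundary residual by moving the boundary.

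The results are stated in Section \ref{sec:2}, and the upper bounds are proved in Section \ref{sec:3}. In Section \ref{sec:4} we build a wave that almost vanishes on the walls of a groove. In Section \ref{sec:5} we move the walls so that it vanishes exactly. Section \ref{sec:6} assembles the obstacle.

\paragraph{Background.} We use elliptic regularity, the Cauchy--Kovalevskaya theorem and the three-ball inequality for harmonic functions without further reference. The facts on Bessel functions are in \cite[Chapter 10]{NIST}. The one Carleman estimate that we quote is stated as Proposition \ref{prop:carleman}.

\section{Setting and main results}\label{sec:2}

\paragraph{Obstacles and scattering problems.} Let $\Omega_-\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded open set which, near each point of its boundary $\Gamma$, is the region on one side of a Lipschitz graph. We assume that $\Omega_+:=\mathbb R^d\setminus\overline{\Omega_-}$ is connected, and we call $\Omega_-$ a Lipschitz obstacle. The unit normal $\nu$ points into $\Omega_+$. We fix $R\ge1$ such that $\overline{\Omega_-}$ lies in the ball $B_R$.

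For $k\ge1$, the sound-soft problem asks for an outgoing $u$ such that
\begin{equation}\label{eq:soft}
\Delta u+k^2u=-f\quad\mbox{in }\Omega_+,\qquad u=0\quad\mbox{on }\Gamma.
\end{equation}
The penetrable problem, with constants $\kappa,c>0$, is
\begin{equation}\label{eq:pen}
\begin{gathered}
\Delta u+k^2u=-f\quad\mbox{in }\Omega_+,\qquad \kappa\Delta u+c^{-2}k^2u=-f\quad\mbox{in }\Omega_-,\\
\gamma^-u=\gamma^+u,\qquad\kappa\partial_\nu^-u=\partial_\nu^+u\quad\mbox{on }\Gamma.
\end{gathered}
\end{equation}
We write $\Omega_R:=\Omega_+\cap B_R$ in the first case and $\Omega_R:=B_R$ in the second. Both problems are uniquely solvable for $f\in L^2(\Omega_R)$, extended by zero. The norm of the cut-off resolvent is
\[
\mathcal R(k):=\sup_{f\ne0}\ \|u\|_{\Omega_R}/\|f\|_{\Omega_R}.
\]
Norms without the name of a space are $L^2$ norms.

\paragraph{The main theorems.} The constants in the following upper bounds depend on the obstacle, on its material parameters and on $R$.

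\begin{theorem}\label{th:A}
For every sound-soft Lipschitz obstacle in $\mathbb R^2$ there is $C$ such that $\mathcal R(k)\le e^{Ck}$ for all $k\ge1$.
\end{theorem}

\begin{theorem}\label{th:B}
There are a Lipschitz obstacle in $\mathbb R^3$, wavenumbers $k_j\to\infty$ and functions $U_j\in H^1_0(\Omega_+)$, with supports shrinking to a circle on $\Gamma$, such that
\[
\|U_j\|_{\Omega_+}=1,\qquad\|(\Delta+k_j^2)U_j\|_{\Omega_+}\le e^{-jk_j}.
\]
In particular, for the sound-soft problem, $k_j^{-1}\log\mathcal R(k_j)\to\infty$.
\end{theorem}

\begin{theorem}\label{th:C}
For every Lipschitz obstacle in $\mathbb R^2$ or $\mathbb R^3$, sound-soft or penetrable, there are $C$ and $M$ such that $\mathcal R(k)\le\exp(Ck^M)$ for all $k\ge1$.
\end{theorem}

\begin{corollary}\label{cor}
For the obstacle of Theorem \ref{th:B}, each of the following estimates is false for every constant $C$.
\begin{itemize}
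\item[{\rm(a)}] $\|\nabla w(t)\|_{\Omega_R}\le C\|\Delta w_0\|_{\Omega_+}/\log t$ for $t\ge2$. Here $w$ solves the Dirichlet wave equation in $\Omega_+$ with initial data $(w_0,0)$, and $w_0\in H^1_0(\Omega_+)$ is any function supported in $B_R$ with $\Delta w_0\in L^2(\Omega_+)$.
\item[{\rm(b)}] $\|(\frac12I+J_k-ikV_k)^{-1}\|_{L^2(\Gamma)\to L^2(\Gamma)}\le e^{Ck}$ for $k\ge1$. Here $V_k$ and $J_k$ are the single layer and adjoint double layer operators.
\item[{\rm(c)}] $\|v\|_{\Omega_R}\le e^{Ck}\|v\|_{\mathcal O}$ for $k\ge1$ and all linear combinations $v$ of Dirichlet eigenfunctions of $\Omega_R$ with eigenvalues at most $k^2$. Here $\mathcal O\Subset\Omega_R$ is any fixed open set.
\end{itemize}
\end{corollary}

\paragraph{Carleman weights.} Let $P_V:=-h^2\Delta+V$, where $\Delta$ is the Laplacian of a smooth metric and $V$ is smooth and real. A smooth real function $\varphi$ is called a \emph{weight for $V$} on a compact set $\mathcal K$ if $\nabla\varphi\ne0$ on $\mathcal K$ and
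\begin{equation}\label{eq:weight}
D^2\varphi(\xi,\xi)+D^2\varphi(\nabla\varphi,\nabla\varphi)-\tfrac12\nabla V\cdot\nabla\varphi>0
\end{equation}
on $\mathcal K$ whenever $\xi\perp\nabla\varphi$ and $|\xi|^2=|\nabla\varphi|^2-V$. The next result is classical; see \cite{Ho,LR,Bu} and the survey \cite{LL}.

\begin{proposition}\label{prop:carleman}
Let $\varphi$ be a weight for $V$ on $\mathcal K$. There is a neighbourhood $\mathcal U$ of $\mathcal K$ such that, for small $h$,
\begin{equation}\label{eq:carleman}
h\|\psi\|^2+h^3\|\nabla\psi\|^2\le C\|e^{\varphi/h}P_Ve^{-\varphi/h}\psi\|^2\qquad\forall\psi\in C_c^\infty(\mathcal U).
\end{equation}
The estimate is uniform under small smooth perturbations of $V$. If $\mathcal K$ is a smooth manifold with boundary, it holds for $\psi\in H^2(\mathcal K)\cap H^1_0(\mathcal K)$ after adding $Ch^3\|\partial_\nu\psi\|^2_{\partial\mathcal K}$ to the right-hand side.
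\end{proposition}

By duality, \eqref{eq:carleman} shows that $P_Vv=f$ has a solution in $\mathcal U$ with
\begin{equation}\label{eq:solve}
\|e^{-\varphi/h}v\|_{\mathcal U}\le Ch^{-1/2}\|e^{-\varphi/h}f\|_{\mathcal U}.
\end{equation}
Suppose that each derivative of $e^{-\varphi/h}f$ is bounded by a power of $1/h$. By interior regularity, the same is then true of $e^{-\varphi/h}v$ near $\mathcal K$.

\section{The upper bounds}\label{sec:3}

\paragraph{Smallness away from the obstacle.} The first step is common to both problems.

\begin{proposition}\label{prop:far}
There is $C$ with the following property. Let $u$ solve \eqref{eq:soft} or \eqref{eq:pen}, with $\|u\|_{\Omega_R}=1$, $\|f\|\le e^{-\tau}$ and $\tau\ge Ck$. Then, with $T:=\sqrt{\tau k}$,
\[
\|u\|_{H^1(\Omega_{5R})}\le Ck^2,\qquad\|u\|_{H^1(B_{5R}\setminus\overline{B_{2R}})}\le Ce^{-T/C}.
\]
\end{proposition}

\begin{proof}
For $r=|x|\ge R$ write $u=\sum_mr^{1-d/2}H_m(kr)Y_m$. Here $H_m$ is the Hankel function of the first kind and $Y_m$ is a spherical harmonic of degree $m+1-d/2$. By Nicholson's formula, $|H_m(x)|$ decreases with $x$ and increases with $m\ge0$. Hence $\mathrm{Re}\int_{\partial B_R}\overline u\,\partial_ru\le0$.

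The real part of Green's identity on $\Omega_R$ now gives $\|\nabla u\|_{\Omega_R}\le Ck$. The first estimate follows from the trace theorem, the monotonicity of $|H_m|$ and interior regularity. The imaginary part of Green's identity gives $\sum_m\|Y_m\|^2\le Ce^{-\tau}$.

Let $\tau/k$ be large. For $m\le T$, the three-term recurrence yields
\[
|H_m(kr)|\le C(1+2T/k)^T\le Ce^{\tau/4}.
\]
For $m>T$ and $x\le6kR$, the identity $xH_m'=xH_{m-1}-mH_m$ yields
\[
x(\log|H_m|)'(x)\le x-m\le-T/2.
\]
The $L^2$ norm of $u$ on $\frac32R<r<6R$ is therefore at most $Ce^{-\tau/4}+Ck(2/3)^{T/2}$. Interior regularity finishes the proof.
\end{proof}

\paragraph{A Carleman estimate at a Lipschitz boundary.} A smooth function $\psi$ is \emph{admissible} at $x_0\in\Omega_+$ if $\nabla\psi(x_0)\ne0$. It is admissible at $x_0\in\Gamma$ if $\nabla\psi(x_0)\cdot\nu$ has a positive essential lower bound on $\Gamma$ near $x_0$.

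\begin{proposition}\label{prop:lip}
Let $\psi$ be positive and admissible at $x_0$, and let $\varphi=e^{a\psi}$ with $a$ large. There are $C$, $t_0$ and a ball centred at $x_0$ such that
\[
t^3\|e^{t\varphi}v\|^2+t\|e^{t\varphi}\nabla v\|^2\le C\|e^{t\varphi}(\Delta+k^2)v\|^2
\]
for all $t\ge\max\{t_0,k\}$ and all $v\in H^1_0(\Omega_+)$ supported in this ball with $\Delta v\in L^2(\Omega_+)$.
\end{proposition}

\begin{proof}
Suppose first that $\Gamma$ is smooth. Put $w=e^{t\varphi}v$, $S=\Delta+k^2+t^2|\nabla\varphi|^2$ and $A=t(2\nabla\varphi\cdot\nabla+\Delta\varphi)$. Then $e^{t\varphi}(\Delta+k^2)v=(S-A)w$, and integration by parts gives
\begin{align*}
\|(S-A)w\|^2={}&\|Sw\|^2+\|Aw\|^2+4t\int D^2\varphi(\nabla w,\nabla\overline w)\\
&+\int\big(4t^3D^2\varphi(\nabla\varphi,\nabla\varphi)-t\Delta^2\varphi\big)|w|^2+2t\int_\Gamma\partial_\nu\varphi\,|\partial_\nu w|^2 .
\end{align*}
The boundary term is non-negative. We have $D^2\varphi\ge-Ca\varphi$ and $D^2\varphi(\nabla\varphi,\nabla\varphi)\ge a^4\varphi^3/C$, with $C$ independent of large $a$. Since $k\le t$ and $\varphi\ge1$, another integration by parts gives
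\[
\int\varphi|\nabla w|^2\le\|Sw\|\,\|\varphi w\|+Ct^2a^2\int\varphi^3|w|^2 .
\]
Taking first $a$ and then $t_0$ large proves the estimate. The constants do not depend on $\Gamma$.

In general, write $\Omega_+=\{x_d>g(x')\}$ in a ball $B$ about $x_0$. Mollify and raise $g$ to obtain smooth functions $g_n\ge g$ that converge uniformly to $g$. The vector $(-\nabla g_n,1)$ is an average of nearby values of $(-\nabla g,1)$, so the sign condition is preserved.

Let $v_n\in H^1_0(B\cap\{x_d>g_n\})$ solve $\Delta v_n=\Delta v$. It is the projection of $v$ for the Dirichlet inner product, so $v_n\to v$ in $H^1$. Apply the estimate to $\chi v_n$, where $\chi\in C_c^\infty(B)$ equals one on the support of $v$, and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
If the theorem fails, there are $u_j,f_j,k_j,\tau_j,T_j$ as in Proposition \ref{prop:far} with $\tau_j/k_j\to\infty$. Then $k_j=o(T_j)$ and $T_j=o(\tau_j)$. On $\overline{\Omega_{4R}}$ define
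\[
F(x):=\inf_{r>0}\ \limsup_{j\to\infty}\ T_j^{-1}\log\|u_j\|_{H^1(B(x,r)\cap\Omega_+)}.
\]
This function is upper semicontinuous and non-positive, and it is negative for $|x|>2R$. Since $\|u_j\|_{\Omega_R}=1$, a covering argument shows that the compact set $Z:=\{F=0\}$ is not empty. We claim that
\begin{equation}\label{eq:claim}
\mbox{if $\psi$ is admissible at $x_0\in Z$, then $\psi|_Z$ has no local maximum at $x_0$.}
\end{equation}

Suppose the contrary. After subtracting $|x-x_0|^2$ and adding a constant, the maximum is strict and $\psi>0$. Let $\varphi$ be as in Proposition \ref{prop:lip}, and let $\chi$ be a cut-off with small support, equal to one near $x_0$. On $\mathrm{supp}\,\nabla\chi$ we have $\varphi<\varphi(x_0)$ near $Z$, and $F$ has a negative upper bound elsewhere. So, for some small $s>0$,
\[
\max_{\mathrm{supp}\,\nabla\chi}(F+s\varphi)<s\varphi(x_0).
\]
Apply Proposition \ref{prop:lip} to $\chi u_j$ with $t=sT_j$. The term with $f_j$ is negligible because $T_j=o(\tau_j)$. Taking logarithms, we obtain $F(x_0)+s\varphi(x_0)<s\varphi(x_0)$. This contradiction proves \eqref{eq:claim}.

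If $Z$ met $\Omega_+$, then by connectedness some open ball disjoint from $Z$ would touch $Z$ at a point of $\Omega_+$. Minus the squared distance to its centre would violate \eqref{eq:claim}. Hence $Z\subset\Gamma$.

We now use $d=2$. Near a point of $Z$ write $\Omega_+=\{x_2>g(x_1)\}$, with $x_1$ in an open interval $I$. Identify this part of $Z$ with a relatively closed set $Z'\subset I$. The function $x_2$ is admissible, so $g|_{Z'}$ has no local maximum. Thus $Z'$ has no isolated points, and
\[
g(q)<\max\{g(p),g(r)\}\qquad\mbox{for all $p<q<r$ in }Z'.
\]
After a reflection, there are $p<q$ in $Z'$ with $g(p)<g(q)$. The displayed inequality implies that, for each $r\in Z'$ with $r\ge q$, we have $g<g(r)$ on $Z'\cap[p,r)$. Such an $r$ cannot be isolated from the right in $Z'$, since it would be a local maximum. As $Z'$ is closed, it contains an interval $[q,q']$, on which $g$ increases strictly.

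Let $m$ be the midpoint of this interval and put $\psi=x_2-e^{a(x_1-m)}$. Since $g'\ge0$, we have $\nabla\psi\cdot(-g',1)\ge1$, so $\psi$ is admissible along the open arc. For large $a$, the function $g(x_1)-e^{a(x_1-m)}$ has an interior maximum in $[q,q']$. This contradicts \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Let $u$ be as in Proposition \ref{prop:far}. It is enough to reach a contradiction when $\tau\ge Ck^M$. Put $\eta=\eta_0k^{-18}$, with $\eta_0$ small.

Subtract from $u$ the free outgoing volume potential of $f$, whose local $H^1$ norm is $O(ke^{-\tau})$, and call the result $u_1$. Then $u_1(x)e^{ks}$ is harmonic in $\Omega_+\times\mathbb R$. Consider a point of $\Omega_+\cap B_{2R}$ at distance at least $\eta$ from $\Gamma$. By the cone property it is joined to $\partial B_{3R}$ by a Harnack chain of at most $C\log(1/\eta)$ balls. The three-ball inequality along the chain gives, at this point,
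\[
|u_1|+|\nabla u_1|\le\eta^{-C}\exp\big(Ck-\eta^CT/C\big).
\]
The right-hand side is at most $\eta$ once $\tau\ge Ck^M$, with $C$ and $M$ large. On the remaining strip, whose measure is $O(\eta)$, we use the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{eq:W11}
\|u\|_{W^{1,1}(\Omega_+\cap B_{2R})}\le Ck^2\eta^{1/2},
\end{equation}
with $C$ independent of $\eta_0$.

In the penetrable case, let $|\psi|\le1$ on $\Omega_-$. A volume potential, cut off inside $B_{2R}$, gives $\phi$ with $\kappa\Delta\phi+c^{-2}k^2\phi=\psi$ in $\Omega_-$ and $\|\phi\|_{C^1}\le Ck$. Green's identities and the transmission conditions give
\[
\int_{\Omega_-}u\psi=\kappa\int_\Gamma u\,\partial_\nu\phi+\int_{\Omega_+}(\nabla u\cdot\nabla\phi-k^2u\phi)-\int f\phi .
\]
By \eqref{eq:W11} and the $L^1$ trace inequality, this is $O(k^5\eta^{1/2})$. So in both cases $\|u\|_{L^1(\Omega_R)}\le Ck^5\eta^{1/2}$, and
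\[
1=\|u\|_{\Omega_R}\le\|u\|_{L^1(\Omega_R)}^{1/3}\|u\|_{L^4(\Omega_R)}^{2/3}\le Ck^3\eta^{1/6}=C\eta_0^{1/6}.
\]
This is false for small $\eta_0$.
\end{proof}

\section{Waves in a corrugated groove}\label{sec:4}

The following picture motivates the construction and is not used in the proofs. An evanescent mode in a thin channel decays faster when the channel narrows and more slowly when it widens. Both effects are weak for a mode that oscillates mostly parallel to the walls. By changing modes at the right places, one can keep the gain and avoid most of the loss. A channel that narrows and widens at all scales is not Lipschitz in the plane. In space it can be, provided that the corrugations run obliquely.

\paragraph{Parameters.} We will fix, in this order, a large integer $L$, a number $\varepsilon>0$ such that $\delta:=\varepsilon L$ is small, and $D_0\ll\varepsilon^3$. These are the same for all grooves. A single groove also depends on three lengths with
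\[
0<16z_0\le z_*\le D/16,\qquad D\le D_0 .
\]
The symbols $\lesssim$ and $\asymp$ hide constants independent of all these parameters. We write $o(1)$ for quantities that are made uniformly small by the choice of $L$, $\delta$ and $D_0$.

The last parameter is $h=1/k$, where $k$ is the first positive zero of the spherical Bessel function $j_n$ and $n\to\infty$. Constants in estimates as $h\to0$ may depend on the groove. We write $P:=-h^2\Delta-1$.

\paragraph{The walls.} Near the equator of the unit sphere we use coordinates $(z,\theta,y)$, where $z-z_*$ is the latitude, $\theta$ is the longitude and $y=1-|x|$. Take $0\le\chi\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\mathbb Z}\chi(2^jz)=1$ for $z>0$. Put
\[
B(z,\zeta):=b_0\sum_{j\in\mathbb Z}\chi(2^jz)\sin(2^j\zeta),\qquad W(z,\theta):=\varepsilon z\,e^{B(z,L(z-\theta))},
\]
where $b_0>0$ is fixed so that $|B|\le\frac1{10}$ and $|z\partial_zB|\le\frac1{10}$. For $z<\frac12$ the function $W$ is $2\pi$-periodic in $\theta$, and
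\begin{equation}\label{eq:W}
\tfrac9{10}\varepsilon z\le W\le\tfrac32\varepsilon z,\qquad|\partial_zW|+|\partial_\theta W|\lesssim\delta,\qquad\partial_zW+\partial_\theta W\ge\tfrac12\varepsilon .
\end{equation}
The groove is $\{0<z<2D,\ 0<y<W\}$. We work on the compact set
\[
\mathcal K:=\{z_0\le z\le D,\ 0\le y\le2\varepsilon z\}.
\]
Its parts $y=0$ and $y=W$ are the outer and the inner wall. Near a wall we use coordinates $(z,\theta,\rho)$, with $\rho=y$ or $\rho=W-y$ respectively.

\paragraph{The envelope.} With $s:=z/z_*$, put
\[
\Phi(z):=-10^{-3}z_*^2\,(s^3+3s^{-1}),\qquad\Lambda(z):=|\Phi(z)|/z .
\]
Then $|\Phi^{(i)}|\lesssim\Lambda z^{1-i}$ for each $i$, and $|\Phi'|\asymp\Lambda$ for $|s-1|\ge0.01$. Note that, for fixed $z$, $\Phi(z)\to-\infty$ as $z_*\to0$.

Let $B_1:=z\partial_\zeta B$, and let $\langle\cdot\rangle$ denote the mean in $\zeta$. Define $Q_\pm(z,\zeta)$ as the periodic solution with mean zero of
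\[
z^2\partial_\zeta^2Q_\pm=K_\pm:=\langle e^{\pm B_1}\rangle-e^{\pm B_1}.
\]
These functions are invariant under $(z,\zeta)\mapsto(2z,2\zeta)$. They are therefore bounded, and they stay bounded when $z\partial_z$ and $z\partial_\zeta$ are applied repeatedly. The function $B_1(z,\cdot)$ has mean zero and is never constant. By Jensen's inequality and compactness, $\langle e^{\pm B_1}\rangle\ge1+2c_1$ for some $c_1>0$. Hence at every point
\begin{equation}\label{eq:alt}
K_\pm\ge c_1\qquad\mbox{or}\qquad\pm B_1\ge\log(1+c_1).
\end{equation}

Let $\chi_0(s)$ be smooth, zero near $s=1$, and one for $|s-1|\ge0.01$. With $\pm$ the sign of $\Phi'$, and with a small absolute constant $\beta>0$ to be chosen, define
\begin{align*}
F_0&:=\Phi+\beta L^{-1}\chi_0(s)\,z|\Phi'|\,Q_\pm(z,L(z-\theta)),\\
F&:=F_0+\tfrac12y^2\big(\partial_zF_0\,\partial_z\log W+\partial_\theta F_0\,\partial_\theta\log W\big).
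\end{align*}
On $\mathcal K$ we have $F=(1+o(1))\Phi$.

Take two more smooth cut-offs with values in $[0,1]$. The first, $\chi_1(s)$, equals one for $|s-1|\le0.03$ and vanishes for $|s-1|\ge0.04$. The second, $\chi_*(s)$, equals one on $[\frac12,2]$ and is supported in $[\frac14,3]$. To each wall we attach two functions of $(z,\theta)$:
\begin{align*}
\mbox{outer wall:}\quad&F_w:=F|_{y=0}+10^{-3}z_*^2\chi_1,&&G:=1+\chi_*\cos^n(z-z_*)\,e^{-F_w/h},\\
\mbox{inner wall:}\quad&F_w:=F|_{y=W},&&G:=1 .
\end{align*}
Since $nh\to1$, for large $n$ we have
\begin{equation}\label{eq:cos}
\begin{aligned}
\cos^n(z-z_*)&\le e^{2\Phi/h}&&\mbox{for }s\in[\tfrac14,\tfrac12]\cup[2,3],\\
\cos^n(z-z_*)&\ge e^{F_w/h}&&\mbox{for }|s-1|\le0.05 .
\end{aligned}
\end{equation}
The first inequality implies that $\partial^\alpha G=O(h^{-|\alpha|})G$. The goal of this section is the following result.

\begin{proposition}\label{prop:wave}
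Given $N$, one can fix $L$, $\varepsilon$ and $D_0$ so that the following holds for every groove and all large $n$. There is a real solution of $Pu=0$, in a neighbourhood of $\mathcal K$ independent of $h$, such that for each wall:
\begin{itemize}
\item[{\rm(a)}] $|\partial^\alpha u|\le h^{-20}Ge^{F_w/h}$ for $|\rho|\le h$ and $|\alpha|\le6$;
\item[{\rm(b)}] $\|e^{-F_w/h}u|_{\rho=0}\|_{C^3}\le h^N$;
\item[{\rm(c)}] $|\partial_\rho u|\ge h^6Ge^{F_w/h}$ on $\rho=0$, outside a set of measure at most $h^5$.
\end{itemize}
Moreover, let
\[
u_*:=\frac{j_n(k|x|)}{j_n'(k)}\cos^n(z-z_*)\,e^{in\theta}.
\]
For some $a_*\in\mathbb C$ with $1\le|a_*|\le3$, the function $u-\chi_*\mathrm{Re}(a_*u_*)$ and its gradient are $O(e^{\Phi/(2h)})$ within distance $h$ of $\mathcal K$.
\end{proposition}

\paragraph{Reflected beams.} The building block is a pair of Gaussian beams that cancel on a wall. The constants must be uniform in the parameter $\lambda$ below, which compares the decay rate with the wavenumber. We write $X=(X',Y)\in\mathbb R^2\times\mathbb R$, and we call the vectors of $\mathbb R^2\times\{0\}$ horizontal.

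\begin{proposition}\label{prop:beam}
Given $J\ge8$ and $C_1\ge1$, there are $\delta_0,c>0$ with the following property. Let $0<\lambda<1$. Let $f(X)$ and $\omega(X')$ be smooth real functions on the unit balls such that $f$, $\partial_Yf$, $\omega$ and $\nabla\omega$ vanish at the origin, and
\[
\|f\|_{C^{J+1}}\le C_1,\qquad\|\omega\|_{C^{J+1}}\le\delta_0,\qquad|\nabla_{X'}\partial_Yf(0)|\le\delta_0 .
\]
Put $g:=\nabla f(0)$ and $\widehat Y:=Y-\omega(X')$. Let $\xi\perp g$ be horizontal, let $q\ge1/C_1$, and assume that
\[
|\xi|^2+q^2=(1-\lambda)^2+\lambda^2|g|^2 .
\]
Assume also one of the following, with derivatives taken at the origin:
\begin{itemize}
\item[{\rm(I)}] $|g|\ge1/C_1$ and $\lambda^2D^2f(g,g)+D^2f(\xi,\xi)+q^2\partial_Y^2f\ge1/C_1$;
\item[{\rm(II)}] $\xi=0$.
\end{itemize}
Then, for small $\hbar$, there is a smooth function $v$ supported in the unit ball such that, uniformly in the data:
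\begin{itemize}
\item[{\rm(i)}] for $|\alpha|\le6$, $\partial^\alpha v$ is $O(\hbar^{-6})e^{\lambda(f-c\widehat Y^2)/\hbar}$ in case {\rm(I)} and $O(\hbar^{-6})e^{\lambda(f+\widehat Y^2/c)/\hbar}$ in case {\rm(II)};
\item[{\rm(ii)}] $(\hbar^2\Delta+(1-\lambda)^2)v$ and each of its derivatives are $O(e^{(\lambda f-c)/\hbar})$ for $|Y|\le\delta_0$;
\item[{\rm(iii)}] $\|(e^{-\lambda f/\hbar}v)|_{\widehat Y=0}\|_{C^3}=O(\hbar^{(J-7)/2})$, and $|\partial_Yv(0)|\ge c/\hbar$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The phases.} Let $\omega_J$ and $f_J$ be the Taylor polynomials of degree $J$ of $\omega$ and of $f(X',\omega(X'))$. In case (I), choose a bounded real symmetric $2\times2$ matrix $H$ with $Hg=-D^2_{X'}f(0)\xi$. In case (II), put $H=0$. With a small constant $b>0$, solve
\begin{gather*}
\nabla S_\pm\cdot\nabla S_\pm=-(1-\lambda)^2,\qquad\partial_YS_\pm(0)=\pm iq,\\
S_\pm(X',\omega_J(X'))=\lambda f_J(X')-\tfrac b2|X'|^2+i\xi\cdot X'+\tfrac i2H(X',X').
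\end{gather*}
The data are compatible and non-characteristic, and they range over a compact family of polynomials. The solutions are thus holomorphic and bounded on a fixed complex ball, and they depend holomorphically on the data.

Fix a sign and drop it from $S_\pm$. Put $\mathbf n:=(\xi,\pm q)$ and $\Psi:=\lambda f-\mathrm{Re}\,S$. Then $\Psi$ and $\nabla\Psi$ vanish at the origin, and the horizontal block of $D^2\Psi(0)$ is $bI$. Write $D^2S(0)=M_1+iM_2$. Differentiating the eikonal equation gives $(M_1+iM_2)(\lambda g+i\mathbf n)=0$, that is,
\[
M_2\mathbf n=\lambda M_1g,\qquad M_1\mathbf n=-\lambda M_2g .
\]
So $M_1(\mathbf n,\mathbf n)=-\lambda^2M_1(g,g)$. At the origin, and for horizontal $e$, it follows that
\begin{align*}
D^2\Psi(\mathbf n,\mathbf n)&=\lambda\big(D^2f(\mathbf n,\mathbf n)+\lambda^2D^2f(g,g)-\lambda b|g|^2\big),\\
D^2\Psi(\mathbf n,e)&=\lambda\big(D^2f(\mathbf n,e)+H(g,e)\mp qD^2\omega(g,e)\big).
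\end{align*}
In case (I), the first quantity is at least $\lambda/(2C_1)$ when $b$ and $\delta_0$ are small, and the second is $O(\lambda\delta_0)|e|$. In case (II), they are $O(\lambda)$ and $O(\lambda)|e|$.

Write $X=X''+t\mathbf n$ with $X''$ horizontal. We claim that the remainder in the second order Taylor expansion of $\Psi$ is
\begin{equation}\label{eq:rem}
O\big(|X||X''|^2+\lambda|X|^3\big).
\end{equation}
Let $S^\circ$ solve the same problem with the term $\lambda f_J$ deleted and $(1-\lambda)^2$ replaced by $|\mathbf n|^2$. The data change by $O(\lambda)$, so $\Psi+\mathrm{Re}\,S^\circ=O(\lambda)$ in $C^3$. The characteristic of $S^\circ$ through the origin contains the real line $\mathbb R\mathbf n$, and $\nabla S^\circ=i\mathbf n$ along it. Hence $\mathrm{Re}\,S^\circ$ and its gradient vanish on $X''=0$. This proves \eqref{eq:rem}.

On a fixed real ball $|X|\le r$ we now have, for small $\delta_0$,
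\begin{equation}\label{eq:Psi}
\Psi\ge c\,(|X''|^2+\lambda Y^2)\ \mbox{ in case (I)},\qquad\Psi\ge c|X'|^2-C\lambda Y^2\ \mbox{ in case (II)}.
\end{equation}

\emph{The amplitudes.} Solve the transport equations
\[
(2\nabla S\cdot\nabla+\Delta S)a_j=-\Delta a_{j-1},\qquad a_{-1}=0,
\]
with $a_0=1$ and $a_j=0$ for $j\ge1$ on $Y=\omega_J$. Then $|a_j|\le C^{j+1}j!$ on a fixed complex ball. To see this, divide by $a_0$ and straighten the vector field to $\partial_t$, in holomorphic coordinates $(\zeta,t)$ in which the surface is $t=0$. Put $\mathfrak d=r_1-|\zeta|-|t|$, with $r_1$ small. If $|a_{j-1}/a_0|\le A\,\mathfrak d^{1-j}$, Cauchy's estimates bound its derivatives up to order two by $Cj^2A\,\mathfrak d^{-j-1}$. Integration in $t$ gives $|a_j/a_0|\le CjA\,\mathfrak d^{-j}$.

Put $a_\pm=\sum_{j\le c/\hbar}\hbar^ja_j$, with $c$ small. Then $a_\pm$ is bounded, and
\[
(\hbar^2\Delta+(1-\lambda)^2)(a_\pm e^{S_\pm/\hbar})=O(e^{-c/\hbar})\,e^{S_\pm/\hbar}.
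\]
Let $v$ be $a_+e^{S_+/\hbar}-a_-e^{S_-/\hbar}$ times a cut-off that is supported in $|X|<r$ and equals one for $|X|\le r/2$.

Property (i) follows from \eqref{eq:Psi}. So does (ii), because $|X''|\ge r/4$ when $|X|\ge r/2$ and $|Y|\le\delta_0$. The function $v$ vanishes on $Y=\omega_J$, and $\omega-\omega_J=O(|X'|^{J+1})$. Between these two graphs $\Psi\ge b|X'|^2/4$. The norm in (iii) is therefore $O(\hbar^{(J+1)/2-4})$. Finally, $\partial_Yv(0)=2iq/\hbar+O(1)$.
\end{proof}

\paragraph{Two weights.} Let $r$ denote the distance to the polar axis. On functions of the form $r^{-1/2}e^{in\theta}v(r,x_3)$, the operator $P$ acts on $v$ as the planar operator $P_V$ with $V=h^2(n^2-\frac14)r^{-2}-1$. This potential tends to $V_*:=r^{-2}-1$.

\begin{proposition}\label{prop:weights}
Let $E:=e^{-y/(\varepsilon z)}$, $\sigma_1:=(1+\Lambda)\varepsilon z$ and $\sigma_2:=|\Phi|/2$. Then
\[
\varphi_1:=F-2\sigma_1+\sigma_1E
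\]
is a weight for $V=-1$ on $\mathcal K$, and
\[
\varphi_2:=2\Phi+\sigma_2E
\]
is a weight for $V_*$ on the meridian section of $\mathcal K$.
\end{proposition}

\begin{proof}
We treat both cases together, with $\sigma=\sigma_i$, $\varphi=\varphi_i$ and $A:=\sigma/(\varepsilon z)$. On $\mathcal K$ we have $E\asymp1$ and $|z\sigma'|+|z^2\sigma''|\lesssim\sigma$. Thus
\[
\nabla(\sigma E)=-AE\,(\nabla y+o(1)),\qquad D^2(\sigma E)=\frac{AE}{\varepsilon z}\,(\nabla y\otimes\nabla y+o(1)).
\]
The rest of $\varphi$ has gradient $\lesssim A$, $y$-derivative $o(1)A$, and Hessian $o(1)A/(\varepsilon z)$. For $\varphi_1$ this uses $|D^2F|\lesssim\Lambda L/z=\delta\Lambda/(\varepsilon z)$. It follows that $-\nabla\varphi\cdot\nabla y\asymp|\nabla\varphi|\asymp A$, and that the sum of the two Hessian terms in \eqref{eq:weight} is positive whenever $|\xi|\lesssim A$.

In the first case $|\xi|\lesssim A$ because $A\ge1$. In the second case $|\xi|\lesssim A$ because $V_*\ge0$. Moreover $\nabla V_*=2\nabla y+o(1)$, so the third term in \eqref{eq:weight} is positive too.
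\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wave}]
Take $J=2N+33$.

\emph{Step 1: rescaling at a wall point.} Let $x_0$ lie on one of the walls. With $z$ and $\Lambda$ evaluated at $x_0$, put
\[
\ell:=z/L,\qquad\lambda:=\frac\Lambda{1+\Lambda},\qquad\hbar:=\frac h{(1+\Lambda)\ell},\qquad f:=\frac{F-F(x_0)}{\Lambda\ell}.
\]
Use Cartesian coordinates $X=(x-x_0)/\ell$, with the $Y$-axis normal to the wall and pointing into the groove. Then
\[
P=-(1+\Lambda)^2\big(\hbar^2\Delta_X+(1-\lambda)^2\big),\qquad(F-F(x_0))/h=\lambda f/\hbar .
\]
We have $\|f\|_{C^{J+1}}\lesssim1$, and the wall is a graph with $\|\omega\|_{C^{J+1}}\lesssim\delta$. In the unit ball, the opposite wall lies at $\widehat Y\asymp\delta$, and $|Y|\lesssim\delta$ on $\mathcal K$.

The quadratic term of $F$ makes the normal derivative very small. On the outer wall it vanishes. On the inner wall, the definition of $F$ and \eqref{eq:W} give
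\[
|\nabla F\cdot\nabla(W-y)|\lesssim\Lambda\delta(D+\delta^2).
\]
Thus $\partial_Yf(0)=o(1)\delta$. Also $\nabla_{X'}\partial_Yf(0)=o(1)$. We apply Proposition \ref{prop:beam} to $f-\partial_Yf(0)\widehat Y$. This function equals $f$ on the wall through $x_0$, and it differs from $f$ by $o(1)\delta^2$ on $\mathcal K$.

\emph{Step 2: the choice of direction.} We verify (I) when $|s-1|\ge0.02$. Let $\varpi:=|\Phi'|/\Lambda\asymp1$, and let $e:=e_z-e_\theta$, where $e_z$ and $e_\theta$ are the unit coordinate vectors. At the origin, up to errors $o(1)$,
\[
g=\varpi(\pm e_z+O(\beta)),\qquad D^2_{X'}f=\varpi\beta K_\pm\,e\otimes e,\qquad\partial_Y^2f=\pm\varpi B_1(1+O(\beta)).
\]
Put $m:=(1-\lambda)^2+\lambda^2|g|^2\asymp1$. For $0<p\le\frac12$, choose $q^2=pm$ and $|\xi|^2=(1-p)m$. The expression in (I), divided by $\varpi$, equals
\begin{equation}\label{eq:bracket}
\beta K_\pm\big(\lambda^2(g\cdot e)^2+(\xi\cdot e)^2\big)\pm pmB_1(1+O(\beta))+o(1).
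\end{equation}
Since $\xi$ is almost parallel to $e_\theta$, the factor of $\beta K_\pm$ is $\asymp1$.

Where the second alternative of \eqref{eq:alt} holds, take $p=\frac12$. Then \eqref{eq:bracket} has a positive lower bound if $\beta$ is small, and this fixes $\beta$. Elsewhere $K_\pm\ge c_1$, and we take for $p$ a small fixed multiple of $\beta$. So (I) holds with a constant $C_1$ that depends only on $J$. At the points of the inner wall with $|s-1|<0.02$ we use (II), which is allowed because $\lambda\le\frac12$ there.

The constants $\delta_0$ and $c$ of Proposition \ref{prop:beam} are now determined. The parameters $L$, $\delta$ and $D_0$ are chosen after them.

\emph{Step 3: exact beams.} Multiply the beam by $e^{F(x_0)/h}$ and call it $v$. By (ii), and because $\sigma_1=\delta(1+\Lambda)\ell$ with $\delta$ small, $Pv$ and its derivatives are $O(e^{\varphi_1/h})$ near $\mathcal K$. By \eqref{eq:solve} we can correct $v$ to an exact solution $v_{x_0}$ of $Pv_{x_0}=0$ near $\mathcal K$. As $\varphi_1\le F-\sigma_1$ on $\mathcal K$, the correction and its derivatives are $O(h^\infty)e^{F/h}$.

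On the opposite wall, $v_{x_0}$ and its derivatives are $O(h^\infty)e^{F_w/h}$. In case (I) this follows from (i), since $c\widehat Y^2$ dominates the error $o(1)\delta^2$ of Step 1. In case (II), the beam meets the outer wall only where $\chi_1=1$. There its exponent exceeds $F$ by at most $C\Lambda\ell\delta^2=o(1)z_*^2$, while $F_w=F+10^{-3}z_*^2$.

Consequently, for both walls and uniformly in $x_0$, the derivatives in (a) of $v_{x_0}$ are $O(h^{-6})e^{F_w/h}$, and its norm in (b) is $O(h^{N+13})$. Moreover, $|\partial_\rho v_{x_0}|\ge2e^{F/h}$ within distance $h^6$ of $x_0$.

\emph{Step 4: the trapped mode.} The function $u_*$ solves $Pu_*=0$ and vanishes on the outer wall. All derivatives of $j_n$ are bounded by one, and $|j_n'(k)|\asymp n^{-7/6}$. So the derivatives in (a) of $\chi_*u_*$ are $O(h^{-8})Ge^{F_w/h}$ near the outer wall.

Kapteyn's inequality gives $|J_\mu(\mu x)|\le\exp(-\mu(1-x^2)^{3/2}/3)$ for $0<x\le1$. Near the inner wall, $\chi_*u_*$ and its derivatives are therefore $O(\exp(-c(\varepsilon z_*)^{3/2}/h))$. This is $O(h^\infty)e^{F_w/h}$, because $F_w\ge-z_*^2$ on the support of $\chi_*$ and $z_*\ll\varepsilon^3$.

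By \eqref{eq:cos}, $P(\chi_*u_*)$ and its derivatives are bounded by $e^{\varphi_2/h}$ times powers of $1/h$. We apply \eqref{eq:solve} in the meridian plane. Since $\varphi_2\le\frac32\Phi<F$ on $\mathcal K$, we obtain an exact solution
\[
v_*=\chi_*u_*+O(h^\infty)e^{F/h}
\]
near $\mathcal K$, with the same bound on the derivatives of the correction. At the points of the outer wall where $G\ge2$, we have $|\partial_\rho v_*|\ge Ge^{F_w/h}$. At the other points of that wall, \eqref{eq:cos} gives $|s-1|>0.05$. There $F_w=F$, and Step 3 applies.

\emph{Step 5: superposition.} Take $v_*$ and the functions $v_{x_0}$, for $x_0$ in an $h^6$-net of the wall points treated in Step 2. This is a family of $O(h^{-12})$ solutions. At each point of each wall, at least one of them satisfies $|\partial_\rho v|\ge Ge^{F_w/h}$.

Let $u$ be the linear combination of all their real and imaginary parts, with independent coefficients uniformly distributed in $[1,2]$. Properties (a) and (b), and the last assertion of the proposition, hold for all values of the coefficients. At a given wall point, conditioning on all coefficients but one shows that the inequality in (c) fails with probability $O(h^6)$. The expected measure of the exceptional set is thus $O(h^6)$, and some choice of the coefficients satisfies (c).
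\end{proof}

\section{Correction of the walls}\label{sec:5}

\paragraph{Removing the residual.} The function $u$ vanishes on the walls only up to a power of $h$, and we need an error $e^{-A/h}$ with $A$ arbitrary. We cannot use the nodal set of $u$ as a new wall, because $\partial_\rho u$ changes sign. Instead we move the wall and add a thin boundary layer at the same time. Put $\rho_0:=\varepsilon z_0/4$.

\begin{proposition}\label{prop:wall}
There is an absolute constant $N$ with the following property. Let $u$ satisfy {\rm(a)--(c)} of Proposition \ref{prop:wave} for one wall, and let $A>0$. For small $h$ there is $\alpha(z,\theta)\in C^2$, compactly supported in $z_0<z<D$ and with $\|\alpha\|_{C^1}\le h^2$, and there is $w\in C^2(\{z_0\le z\le D,\ \rho\ge\alpha\})$, vanishing for $\rho\ge\rho_0$, such that
\begin{gather*}
u+w=0\quad\mbox{on }\{\rho=\alpha,\ 2z_0\le z\le D/2\},\\
|w|+|\nabla w|\le e^{F_w/h},\qquad|Pw|\le e^{-A/h}.
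\end{gather*}
\end{proposition}

\begin{proof}
In this proof the exponent in $h^{-C}$ is always an absolute constant. The groove and $A$ affect only multiplicative constants and the required smallness of $h$.

Extend $F_w$ and the metric, written in the coordinates $(z,\theta,\rho)$, smoothly and periodically in $z$. The wall becomes part of a torus $\Sigma$. Let $\mathcal M:=\Sigma\times[0,\rho_0]$ and $\mathcal M':=\Sigma\times[0,\rho_0/2]$. Choose a cut-off $0\le\vartheta(z)\le1$, supported in $(z_0,D)$ and equal to one on $[2z_0,D/2]$. On $\Sigma$ define
\[
g_0:=\vartheta^2G^{-1}e^{-F_w/h}\,\partial_\rho u|_{\rho=0},\qquad g_1:=1-\vartheta .
\]
Then $\|g_i\|_{C^3}\le h^{-C}$, and $|g_0|+|g_1|\ge h^6/4$ outside a set $\mathcal E$ of measure at most $h^5$.

Put $\varphi:=F_w+K(e^{-a\rho}-1)$. If first $a$ and then $K$ are large, $\varphi$ is a weight for $V=-1$ on $\mathcal M$. Indeed, as $K\to\infty$, the left-hand side of \eqref{eq:weight} is at least $K^3e^{-3a\rho}(ca^4-Ca^3)-O(K^2)$. We also take $K$ so large that $\varphi\le-A$ for $\rho\ge\rho_0/4$. Let $P_\varphi:=e^{-\varphi/h}Pe^{\varphi/h}$.

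\emph{Step 1: an estimate for the adjoint.} Let $\psi\in H^2(\mathcal M)\cap H^1_0(\mathcal M)$ satisfy $\partial_\rho\psi=0$ on $\rho=\rho_0$, and let $\mu$ be its outer normal derivative on $\Sigma$. We claim that
\begin{equation}\label{eq:obs}
\|\psi\|\le h^{-C}\mathsf Y,\qquad\mathsf Y:=\|P_\varphi^*\psi\|+\sum_{i=0,1}\|g_i\mu\|_{H^{-4}(\Sigma)}.
\end{equation}
Proposition \ref{prop:carleman} gives
\begin{equation}\label{eq:obs0}
\|\psi\|+h\|\nabla\psi\|\le C\big(h^{-1/2}\|P_\varphi^*\psi\|+h\|\mu\|_\Sigma\big).
\end{equation}
By the $H^2$ estimate for the Dirichlet Laplacian,
\[
\|\mu\|_{L^4(\Sigma)}+\|\mu\|_{H^{1/2}(\Sigma)}\le C\|\Delta\psi\|\le C\big(h^{-5/2}\|P_\varphi^*\psi\|+h^{-1}\|\mu\|_\Sigma\big).
\]
H\"older's inequality gives $\|\mu\|_{\mathcal E}\le Ch^{5/4}\|\mu\|_{L^4(\Sigma)}$, so the contribution of $\mathcal E$ to $\|\mu\|_\Sigma$ can be absorbed. Hence
\[
\mathsf X:=\|P_\varphi^*\psi\|+\|\mu\|_\Sigma\le h^{-C}\Big(\|P_\varphi^*\psi\|+\sum_i\|g_i\mu\|_\Sigma\Big).
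\]
Interpolation between $H^{-4}$ and $H^{1/2}$ bounds the right-hand side by $h^{-C}\mathsf Y^{1/9}\mathsf X^{8/9}$. Therefore $\mathsf X\le h^{-C}\mathsf Y$, and \eqref{eq:obs} follows from \eqref{eq:obs0}.

\emph{Step 2: the linear problem.} Consider the operator
\[
\mathcal L(v,a_0,a_1):=\big(P_\varphi v,\ v|_\Sigma+g_0a_0+g_1a_1\big),
\]
acting from $C^{2,1/2}(\mathcal M')\times C^{2,1/2}(\Sigma)^2$ to $C^{0,1/2}(\mathcal M')\times C^{2,1/2}(\Sigma)$. All spaces are real. We show that $\mathcal L$ has a linear right inverse $\mathcal L^\dagger$ of norm at most $h^{-C}$.

After lifting the boundary datum and extending the other one to $\mathcal M$, it is enough to treat data $(f,0)$. By \eqref{eq:obs} and the Riesz representation theorem, there are $v\in L^2(\mathcal M)$ and $a_i\in H^4(\Sigma)$ such that
\[
(f,\psi)=(v,P_\varphi^*\psi)-h^2\sum_i(g_ia_i,\mu)_\Sigma
\]
for all $\psi$ as in Step 1. They depend linearly on $f$ and are bounded by $h^{-C}\|f\|$. This identity is the formulation by transposition of
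\[
P_\varphi v=f,\qquad v|_\Sigma=-g_0a_0-g_1a_1 .
\]
Since $H^4(\Sigma)\subset C^{2,1/2}(\Sigma)$, local elliptic regularity up to $\Sigma$ gives $v\in C^{2,1/2}(\mathcal M')$. This takes a fixed number of bootstrapping steps, each of which loses a fixed power of $h$.

\emph{Step 3: the nonlinear problem.} Given $\mathbf x=(v,a_0,a_1)$, put $\alpha:=\vartheta a_0/G$, so that $\|\alpha\|_{C^{2,1/2}}\le Ch^{-3}\|\mathbf x\|$. Let $P^\alpha$ be the pull-back of $P$ under $(z,\theta,\rho)\mapsto(z,\theta,\rho+\alpha)$. For $\|\mathbf x\|\le h^6$ define
\[
\mathcal F(\mathbf x):=\Big(e^{-\varphi/h}P^\alpha e^{\varphi/h}v,\ \ v|_\Sigma+\vartheta e^{-F_w/h}u|_{\rho=\alpha}+g_1a_1\Big),
\]
and write $\mathcal F(\mathbf x)=\mathcal F(0)+\mathcal L\mathbf x+\mathcal N(\mathbf x)$.

The first component of $\mathcal N$ is $e^{-\varphi/h}(P^\alpha-P)e^{\varphi/h}v$. The coefficients of $P^\alpha$ are smooth functions of $\alpha$ and of its first two derivatives. By Taylor's formula, the second component of $\mathcal N$ is
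\[
\frac{\vartheta^3a_0^2}{G}\int_0^1(1-t)\,G^{-1}e^{-F_w/h}\,\partial_\rho^2u|_{\rho=t\alpha}\,\mathrm dt .
\]
Using (a) and $G\ge1$, we conclude that
\[
\|\mathcal N(\mathbf x)-\mathcal N(\mathbf x')\|\le h^{-C}(\|\mathbf x\|+\|\mathbf x'\|)\,\|\mathbf x-\mathbf x'\| .
\]
By (b), $\|\mathcal F(0)\|\le Ch^N$. If $N$ is a large absolute constant, the map $\mathbf x\mapsto-\mathcal L^\dagger(\mathcal F(0)+\mathcal N(\mathbf x))$ is therefore a contraction of the ball of radius $h^{N/2}$. Its fixed point satisfies $\mathcal F(\mathbf x)=0$.

Multiply $e^{\varphi/h}v$ by a cut-off in $\rho$ that equals one on $[0,\rho_0/4]$ and vanishes near $\rho_0/2$. Transport the product to $\{\rho\ge\alpha\}$ and call it $w$. The boundary condition holds where $\vartheta=1$. The bound on $w$ follows from $\varphi\le F_w$. Finally, $Pw$ comes only from the derivatives of the cut-off, which are supported where $\varphi\le-A$.
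\end{proof}

\section{The obstacle}\label{sec:6}

\paragraph{One groove.} Take $N$ from Proposition \ref{prop:wall}, and fix $L$, $\varepsilon$ and $D_0$ as in Proposition \ref{prop:wave}.

\begin{proposition}\label{prop:groove}
Let $D\le D_0$ and $A\ge2$. One can choose $z_*$ and $z_0$ so that, for all large $n$, there are a perturbed groove
\[
\mathcal G:=\{0<z<2D,\ \alpha_{\rm out}<y<W-\alpha_{\rm in}\},
\]
with $\alpha_{\rm out}$ and $\alpha_{\rm in}$ as in Proposition \ref{prop:wall}, and a nonzero $U\in C^2(\overline{\mathcal G})\cap H^1_0(\mathcal G)$, supported in $2z_0\le z\le D/2$, such that
\[
\|(\Delta+k^2)U\|_{\mathcal G}\le e^{-Ak}\|U\|_{\mathcal G}.
\]
\end{proposition}

\begin{proof}
Choose $z_*$ so small that $\Phi\le-4A$ on $[D/4,D]$. Then choose $z_0$ so small that $\Phi\le-4A$ on $[z_0,4z_0]$. Take $u$ from Proposition \ref{prop:wave}, and apply Proposition \ref{prop:wall} to both walls, with $2A$ in place of $A$. Put
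\[
U:=\chi_2(z)\,(u+w_{\rm out}+w_{\rm in}),
\]
where $\chi_2$ is supported in $(2z_0,D/2)$ and equals one on $[4z_0,D/4]$.

Each boundary layer vanishes near the opposite wall, so $U=0$ on $\partial\mathcal G$. On the support of $\chi_2'$ we have $\chi_*=0$, so the three terms and their gradients are $O(e^{-2A/h})$ there. Hence $PU=O(e^{-2A/h})$.

On the other hand, $U-\chi_*\mathrm{Re}(a_*u_*)$ is exponentially small, because $\Phi<0$. The radial factor of $u_*$ vanishes at $y=0$ with slope $-k$. By Bessel's equation, its modulus is bounded below for $y$ between two small fixed multiples of $h$. Thus $\|U\|_{\mathcal G}\ge h^C$, and the result follows for small $h$.
\end{proof}

\paragraph{Infinitely many grooves.} It remains to put these grooves into one obstacle. The last inequality in \eqref{eq:W} is what makes the result Lipschitz.

\begin{proof}[Proof of Theorem \ref{th:B}]
For $j\ge1$, apply Proposition \ref{prop:groove} with $D=D_j:=4^{-j}D_0$, $A=2j$, and $n$ so large that $h\le D_j$. Dilate the groove by the factor $1+D_j$ and translate it by $-\frac32D_j$ along the $x_3$-axis. Call the result $\mathcal G_j$. Let $U_j$ be the transported and normalized function, and put $k_j:=k/(1+D_j)$.

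In cylindrical coordinates $(r,\theta,x_3)$, the set $\mathcal G_j$ lies in $1+D_j/2<r<1+2D_j$, so the grooves are disjoint. The part $z\le D_j$ of $\mathcal G_j$ lies in $x_3<0$, and the end $z=2D_j$ lies in $x_3>0$. Define
\[
\Omega_+:=\big(\mathbb R^3\setminus\{r\le2,\ -1\le x_3\le0\}\big)\cup\bigcup_{j\ge1}\mathcal G_j,\qquad\Omega_-:=\mathbb R^3\setminus\overline{\Omega_+}.
\]
The set $\Omega_+$ is open and connected.

The Lipschitz property only needs checking at boundary points $x_0$ with $|r-1|\le2D_0$ and $|x_3|\le2D_0$. Near such a point, $\Omega_+$ is the union of $\{x_3>0\}$ and the grooves. On $\mathcal G_j$, the gradients of its coordinates $z,\theta,y$ are $e_3,e_\theta,-e_r$ up to errors $O(D_0)$. Consider the vector
\[
e:=e_3+e_\theta-\tfrac14\varepsilon\,e_r,
\]
evaluated at $x_0$. Let $|e'-e|\le\varepsilon/20$. By \eqref{eq:W}, and since $D_0\ll\varepsilon$ and $\delta$ is small, the four functions
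\[
z,\qquad x_3,\qquad y-\alpha_{\rm out},\qquad W-\alpha_{\rm in}-y
\]
increase in the direction $e'$. This holds on $\mathcal G_j$ in a ball about $x_0$ that does not depend on $j$.

A point of $\mathcal G_j$ moving within this ball in the direction $e'$ therefore stays in $\mathcal G_j$ until it enters $\{x_3>0\}$. So $\Omega_+$ is locally invariant under translations by an open cone with axis $e$. Near $x_0$ it is then the region above a Lipschitz graph over $e^\perp$.

Extend $U_j$ by zero. Near its support, the walls of $\mathcal G_j$ belong to $\Gamma$. Hence $U_j\in H^1_0(\Omega_+)$ and $\|(\Delta+k_j^2)U_j\|_{\Omega_+}\le e^{-jk_j}$. A compactly supported function is outgoing, so $\mathcal R(k_j)\ge e^{jk_j}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Write $f_j:=-(\Delta+k_j^2)U_j$. For large $j$ we have $\|\nabla U_j\|\ge k_j-1$ and $\|\Delta U_j\|\le2k_j^2$.

(a) Take $w_0=U_j$. The difference $w-\cos(k_jt)U_j$ has zero initial data and a source of norm at most $e^{-jk_j}$. Its energy norm is therefore at most $te^{-jk_j}$. Let $t_j$ be the largest multiple of $2\pi/k_j$ below $e^{jk_j}$. Then $\|\nabla w(t_j)\|_{\Omega_R}\ge k_j-2$, whereas $\|\Delta U_j\|/\log t_j=O(k_j/j)$.

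(b) Let $p_j$ be the outgoing volume potential of $f_j$, and let $\mu_j:=\partial_\nu^+U_j\in L^2(\Gamma)$. By Green's representation formula, $p_j$ minus the single layer potential of $\mu_j$ equals $U_j$ in $\Omega_+$ and zero in $\Omega_-$. The kernel is bounded by $|x-x'|^{-1}$, so the first identity gives $1\le C(\|f_j\|+\|\mu_j\|_\Gamma)$. The second gives
\[
\|(\tfrac12I+J_{k_j}-ik_jV_{k_j})\mu_j\|_\Gamma=\|\partial_\nu p_j-ik_jp_j\|_\Gamma\le Ck_j^3e^{-jk_j}.
\]

(c) Let $v_j$ be the projection of $U_j$ onto the Dirichlet eigenfunctions of $\Omega_R$ with eigenvalues at most $k_j^2+1$. Then $\|U_j-v_j\|\le e^{-jk_j}$. For large $j$ the function $U_j$ vanishes on $\mathcal O$. Hence $\|v_j\|_{\mathcal O}\le e^{-jk_j}$, while $\|v_j\|_{\Omega_R}\ge\frac12$.
\end{proof}

\end{document}
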